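\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath}
\newcommand{\Q}{\mathbb Q}\newcommand{\R}{\mathbb R}\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}\newcommand{\A}{\mathbb A}\newcommand{\I}{\mathbb I}
\newcommand{\D}{\mathbb D}\newcommand{\PP}{\mathbb P}
\newcommand{\cK}{\mathcal K}\newcommand{\cO}{\mathcal O}\newcommand{\cU}{\mathcal U}
\newcommand{\fh}{\mathfrak h}\newcommand{\sF}{\mathsf F}\newcommand{\sH}{\mathsf H}
\newcommand{\sw}{\mathsf w}
\newcommand{\GL}{{\rm GL}}\newcommand{\SL}{{\rm SL}}\newcommand{\U}{{\rm U}}
\newcommand{\Gal}{{\rm Gal}}\newcommand{\Aut}{{\rm Aut}}
\DeclareMathOperator{\Ind}{Ind}\DeclareMathOperator{\tr}{tr}\DeclareMathOperator{\Tr}{Tr}
\theoremstyle{plain}
\newtheorem{thm}[subsubsection]{Theorem}
\newtheorem{lem}[subsubsection]{Lemma}
\newtheorem{cor}[subsubsection]{Corollary}
\newtheorem{prop}[subsubsection]{Proposition}

\begin{document}

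\title{Central Values, Periods, and Artin Twists}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Fix an arbitrary Artin representation $\rho$ of $\Gal(\overline\Q/\Q)$, a prime $p\ge5$, and a tame level. For all but finitely many $p$-ordinary non-CM newforms $f$ of weight two, we prove that $L(s,f\otimes\rho)$ is holomorphic and nonzero at its centre, and that the central value satisfies Deligne's conjecture, Galois equivariance included. Consequently, over any given number field, almost all of the corresponding modular abelian varieties have analytic rank zero and satisfy the Birch--Swinnerton-Dyer formula up to a rational factor.
\end{abstract}

\maketitle

\section{Introduction}

Let $f$ be a newform of weight two and $\rho$ an Artin representation over $\Q$. The only critical point of $L(s,f\otimes\rho)$ is its centre $s=1$. Deligne's conjecture \cite{De79} on this value is known in several cases:
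\begin{itemize}
\item $\rho$ of dimension one, or odd of dimension two (Shimura \cite{Sh}, with \cite{KW});
\item $f$ attached to an elliptic curve, and $\rho$ factoring through a Kummer extension $\Q(\mu_{p^n},\sqrt[p^n]{a})$ (Bouganis--Dokchitser \cite{BD});
\item $f$ with complex multiplication and $\rho$ monomial (Kufner \cite{Ku}, building on work of Blasius, Harder, and Kings--Sprang).
\end{itemize}
For non-CM forms the proofs use modular forms over totally real fields. Brauer induction has also been combined with automorphy over such fields to study critical values; see \cite{Vi}, \cite{BG}.

Deligne and Raghuram \cite{DR} compute how motivic periods behave under tensor products and restriction of scalars. They allow any base field, and any Artin motive as a tensor factor. Through \cite{De79}, their formulas predict identities between $L$-values which lie far outside the above list.

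The aim of this article is to prove the conjecture itself, with no condition on $\rho$, for almost all ordinary forms of weight two. The representation need not be monomial, its image need not be solvable, and complex conjugation may act in any way.

Brauer's theorem leads to twists of $f$ by characters of arbitrary number fields, and three difficulties appear. One needs $f$ to be automorphic over these fields. The periods attached to $f$ over them have no visible relation with the motive of $f$. Finally, at the centre, Brauer's formula may read $0/0$. We prove the required base change, we refine Brauer's theorem so that the unknown periods cancel, and we exclude the zeros by moving in a Hida family to a point where the value is no longer central.

The result falls short of the conjecture for every $f$. The finite exceptional set is not determined, so we cannot say whether a given elliptic curve avoids it.

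The main result is Thm.\,\ref{thm:main}, stated and proved in Sect.\,\ref{sec:main}. The base change theorem it uses, Thm.\,\ref{thm:bc}, is proved in Sect.\,\ref{sec:bc}. Sect.\,\ref{sec:ex} contains examples.

\section{The main theorem on central values}\label{sec:main}

\subsection{Artin twists and their periods}

We fix $\overline\Q\subset\C$. For a Dirichlet character $\chi$, the function $L(s,f\otimes\chi)$ has almost all the Euler factors of $\sum a_n\chi(n)n^{-s}$, and $g(\chi)$ is the Gauss sum. A \emph{character of $F$} is a character of finite order of $\Gal(\overline\Q/F)$, or the corresponding Hecke character. Its \emph{signature} is the family of its signs at the real places. Its induction to $\Q$ is written $\Ind_F\chi$.

A number $A(f,\rho)$ is \emph{equivariant} if $\sigma A(f,\rho)=A(f^\sigma,\rho^\sigma)$ for all $\sigma\in\Aut(\C)$. In weight two, each Euler factor of $L(s,f\otimes\rho)$ is finite, nonzero and equivariant at $s=1$. Finitely many of them may therefore be ignored.

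By \cite{Sh} there are periods $u^\pm(f)$ such that $L(1,f\otimes\chi)/(g(\chi)u^{\chi(-1)}(f))$ is equivariant for all Dirichlet characters $\chi$. They are the periods $c^\pm(M(f)(1))$ \cite[\S7]{De79}. Let $d^\pm$ be the multiplicity of $\pm1$ as an eigenvalue of complex conjugation on $\rho$. Deligne's period for the twist is
\begin{equation}\label{eq:period}
\Omega(f,\rho)=g(\det\rho)\,u^+(f)^{d^+}u^-(f)^{d^-};
\end{equation}
the computation is written out in \cite[\S2]{DEW}. His conjecture for $f\otimes\rho$ says that $L(1,f\otimes\rho)/\Omega(f,\rho)$ is equivariant. All of this extends multiplicatively to virtual representations.

\subsection{Statement}

Fix a prime $p\geq5$, an isomorphism $\C\simeq\overline\Q_p$, and an integer $M$ prime to $p$. Let $\mathcal S(M,p)$ be the set of non-CM newforms of weight two, of level dividing $Mp^n$ for some $n$, whose coefficient $a_p$ is a $p$-adic unit. By Hida theory \cite{Hi86}, this set is infinite as soon as it is not empty.

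\begin{thm}\label{thm:main}
Let $N/\Q$ be any finite Galois extension. For all but finitely many $f\in\mathcal S(M,p)$, the following hold.
\begin{enumerate}
\item[(i)] For every representation $\rho$ of $\Gal(N/\Q)$, the functions $L(s,f^\sigma\otimes\rho^\sigma)$ are meromorphic on $\C$, and holomorphic and nonzero at $s=1$. Moreover
$$
\sigma\left(\frac{L(1,f\otimes\rho)}{\Omega(f,\rho)}\right)=\frac{L(1,f^\sigma\otimes\rho^\sigma)}{\Omega(f^\sigma,\rho^\sigma)}\qquad(\sigma\in\Aut(\C)).
$$
\item[(ii)] The same identity holds for $\rho=\Ind_F\chi$, for every subfield $F\subset N$ and every character $\chi$ of $F$, of any conductor.
\end{enumerate}
\end{thm}

\subsection{Periods over a number field}

Let $f$ be a non-CM newform of weight $k\ge2$, and $\pi$ its unitary automorphic representation. For each prime $\ell$ at which $\pi$ is supercuspidal, choose a finite Galois extension $L_\ell/\Q_\ell$ over which it ceases to be so.

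\begin{thm}\label{thm:bc}
For every number field $F$ there is a cuspidal representation $\pi_F$ of $\GL_2(\A_F)$ with the following property. At a place $w$ not above one of these primes $\ell$, it is the local base change of $\pi$. At a place $w\mid\ell$, the two representations agree after base change to $F_wL_\ell$.
\end{thm}

Granting this, Brauer's theorem gives the meromorphic continuation of every $L(s,f\otimes\rho)$.

Suppose that $k=2$. Then $L(s,f\otimes\Ind_F\chi)$ is holomorphic at $1$. The representation $\pi_F$ is cohomological, and its conjugate by $\sigma$ is the one attached to $f^\sigma$. We apply the rationality theorem for $\GL_2\times\GL_1$ over a number field (\cite[Thm.\,I(i)]{Hi94}, \cite[Thm.\,1.1]{Ra}). For each signature $\epsilon$ it gives numbers $\omega_\epsilon(f^\sigma,F)\in\C^*$ such that
$$
\frac{L(1,f\otimes\Ind_F\chi)}{g(\chi_\Q)\,\omega_\epsilon(f,F)}
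$$
is equivariant for every $\chi$ of signature $\epsilon$. Here $\chi_\Q$ is the restriction of $\chi$ to the id\`eles of $\Q$; its Gauss sum transforms under $\Aut(\C)$ as that of $\chi$ does.

One has $\det\Ind_F\chi=\chi_\Q\det\Ind_F1$, and $g(\psi\psi')/(g(\psi)g(\psi'))$ is equivariant. So, if $\chi,\chi'$ have the same signature and $L(1,f\otimes\Ind_F\chi')\neq0$, the conjugate values are nonzero as well, and
\begin{equation}\label{eq:ratio}
\frac{L(1,f\otimes\Ind_F(\chi-\chi'))}{\Omega(f,\Ind_F(\chi-\chi'))}\quad\text{is equivariant.}
\end{equation}

\subsection{Brauer induction with signs}

The next proposition refines the degree zero form of Brauer's theorem \cite[1.5]{De73}.

\begin{prop}\label{prop:brauer}
Let $x$ be a virtual Artin representation over a number field $F$, whose character vanishes at $1$ and at every complex conjugation. Then $x$ is an integral combination of terms $\Ind_{F'}^F(\chi-\chi')$, where $\chi,\chi'$ are characters of a finite extension $F'$ with the same signature.
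\end{prop}

\begin{proof}
Write $\equiv$ for congruence modulo the span of these terms. Induction preserves congruences. For each real place $v$, choose a quadratic character $\chi_v$ which is odd at $v$ only.

For $v\ne v'$, the characters $\chi$ and $\chi\chi_v$ acquire the same signature over the quadratic extension cut out by $\chi_v\chi_{v'}$. Inducing back gives
$\chi+\chi\chi_v\chi_{v'}\equiv\chi\chi_v+\chi\chi_{v'}$. It follows that
\begin{equation}\label{eq:affine}
\chi\equiv1+\sum_{v:\ \chi\text{ odd at }v}(\chi_v-1).
\end{equation}
The virtual character $n+\sum n_v(\chi_v-1)$ has degree $n$, and trace $n-2n_v$ at $v$. The proposition therefore holds whenever $x$ is congruent to a combination of characters of $F$.

It suffices to show that, for each prime $\ell$, some multiple of $x$ prime to $\ell$ is $\equiv0$. By Brauer's theorem and the projection formula, we may suppose that $x$ factors through the product of a cyclic group and an $\ell$-group. An irreducible representation of such a group is $\psi\otimes\Ind_{F'}^F\chi$, with $\psi$ a character, $\chi$ of $\ell$-power order, and $F'/F$ a tower of cyclic extensions of degree $\ell$. If $\ell$ is odd, it is $\equiv[F':F]\psi$, because characters of odd order have trivial signature.

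For $\ell=2$ it is enough to prove that, for $F'/F$ quadratic, $\Ind_{F'}^F\chi$ is congruent to a combination of characters. This is clear for $\chi=1$. By \eqref{eq:affine} over $F'$, there remains $r=\Ind_{F'}^F\chi_{v'}$. The image of $r$ is the group of the eight signed permutation matrices, and no complex conjugation acts by $-1$. Thus $r$ is induced from a character of the field $F''$ cut out by $\det r$, and this character has trivial signature. Hence $r\equiv\Ind_{F''}^F1=1+\det r$.
\end{proof}

\subsection{Nonvanishing in a Hida family}

\begin{prop}\label{prop:nv}
Let $\chi$ be a character of a number field $F$. Then $L(1,f\otimes\Ind_F\chi)\ne0$ for all but finitely many $f\in\mathcal S(M,p)$.
\end{prop}

We interpolate the value at $s=1$ while the weight varies. Over $\Q$ this is the improved $p$-adic $L$-function of Greenberg--Stevens \cite{GS}. For the use of noncentral values to show that central ones are nonzero, compare \cite{DJR}.

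\begin{proof}
The forms in $\mathcal S(M,p)$ lie in finitely many Hida families, none of whose arithmetic specializations has CM. Consider one of them. Its coefficient ring $\I$ is a local domain, finite over $\Z_p[[T]]$, which we enlarge to contain the values of $\chi$. A nonzero element of $\I$ vanishes at only finitely many arithmetic points $x$.

Write $f_x$ for the specialization at $x$ and $k\ge2$ for its weight. Put $\Pi_x=\pi_{x,F}\otimes|\det|^{(2-k)/2}$. Up to finitely many Euler factors, $L(\frac12,\Pi_x\otimes\chi)$ is $L(1,f_x\otimes\Ind_F\chi)$. Away from a finite set of places, the Hecke eigenvalues of $\Pi_x$ are the specializations of one $\I$-valued system $\vartheta$. For $\ell\mid M$, the Galois representation of the family becomes unipotently ramified over a fixed finite extension $L_\ell$. By Thm.\,\ref{thm:bc}, the conductors of the $\Pi_x$ are therefore bounded away from $p$.

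\smallskip
\emph{A class in the family.} Let $Y$ be the locally symmetric space of $\GL_2/F$, of level $\Gamma_0(p)$ at $p$ and of sufficiently deep fixed level elsewhere. Let $q$ be the number of infinite places of $F$. Let $\lambda:\Z_p^*\to\I^*$ be the character which specializes to $z^{k-2}$ times the $p$-part of the nebentypus. Let $\D$ be the module of $\I$-valued measures on $\cO_F\otimes\Z_p$. Integral matrices with $p\mid c$ and $d$ a unit act on it by
$$
\int\phi\ d\big(\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)\nu\big)=\int\lambda\big(N_{F/\Q}(cz+d)\big)\,\phi\Big(\frac{az+b}{cz+d}\Big)\,d\nu(z).
$$

We use Hida's finiteness and control theorems over a number field (\cite{Hi93}, \cite{Hi94b}; see \cite{BW} for the language of distributions), in the following form. The ordinary part of $R\Gamma_c(Y,\D)$ for $U_p=\sum_b\left(\begin{smallmatrix}p&b\\0&1\end{smallmatrix}\right)$ is a perfect complex of $\I$-modules. Taking moments identifies its specialization at an arithmetic point with the ordinary part of the classical compactly supported cohomology of that weight and nebentypus.

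After inverting one nonzero element of $\I$, all the cohomology modules are free and commute with specialization. After inverting another, the same holds for the submodule of $H^q$ on which the Hecke operators act by $\vartheta$ and the real places act by the signature of $\chi$. This submodule is nonzero, since each $\Pi_x$ contributes to its fibre. Choose a nonzero element and clear denominators, to get $\Phi\in H^q_c(Y,\D)$.

For almost all $x$, the class $\Phi_x$ is nonzero. By strong multiplicity one it is cuspidal, and corresponds to a vector $\phi_x$ in the finite part of $\Pi_x$. At each place above $p$, this vector lies on the ordinary line.

\smallskip
\emph{Evaluation.} Take $g\in\GL_2(\A_{F,\rm fin})$ with $g_p=\left(\begin{smallmatrix}1&p^{-r}\\0&1\end{smallmatrix}\right)$. The map $y\mapsto{\rm diag}(y,1)g$ defines a Borel--Moore cycle of dimension $q$ in $Y$. Along it, the structure group of $\D$ consists of matrices $\left(\begin{smallmatrix}a&b\\0&1\end{smallmatrix}\right)$, and these preserve total mass. Integrating the total mass of $\Phi$ against $\chi(y)$ gives an element $E_g\in\I$.

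At $x$ this is the classical modular symbol, and Hecke's integral gives
\begin{equation}\label{eq:ev}
E_g(x)=c_x\,L(\tfrac12,\Pi_x\otimes\chi)\,Z(g\phi_x).
\end{equation}
Here $Z$ is the product, over the finite places, of the local zeta integrals divided by the local $L$-factors. The archimedean constant $c_x$ is nonzero (\cite{Hi94}, \cite{Su}).

Choose $x_0$ of weight $k\geq4$ with $\Phi_{x_0}\ne0$. In the unitary normalization, the $L$-value in \eqref{eq:ev} is taken at $s_0=(3-k)/2<0$, where the gamma factors are finite. It is nonzero, by the functional equation and the Euler product.

Above $p$, the Kirillov function of the ordinary vector of $\pi_{x_0,F}$ is $1_\cO(y)|y|^{1/2}\xi(y)$ with $\xi$ unitary. For $r$ large, the zeta integral of its translate is a nonzero multiple of Tate's factor $\gamma(s_0,\xi\chi)^{-1}$. This factor and the local $L$-factor are finite and nonzero, as $s_0\ne0,1$. Away from $p$, irreducibility lets us choose $g$ so that the remaining part of $Z(g\phi_{x_0})$ is nonzero.

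Thus $E_g\ne0$. So $E_g(x)\neq0$ at almost all points of weight two, and \eqref{eq:ev} gives the proposition.
\end{proof}

\subsection{Proof of Thm.\,\ref{thm:main}}

Make a finite list of representations. It consists of the irreducible representations of $\Gal(N/\Q)$ and, for each $F\subset N$ and each signature $\epsilon$, of one $\Ind_F\chi_\epsilon$ with $\chi_\epsilon$ of that signature. Fix an odd quadratic Dirichlet character $\eta$. By Prop.\,\ref{prop:brauer}, each $\rho$ in the list can be written
$$
\rho=d^+\cdot1+d^-\cdot\eta+\sum_in_i\Ind_{F_i}(\chi_i-\chi_i'),
$$
with $\chi_i$ and $\chi'_i$ of the same signature.

By Prop.\,\ref{prop:nv}, for almost all $f$, the values at $1$ attached to $1$, to $\eta$, and to all the $\Ind\chi_i$ and $\Ind\chi'_i$ are nonzero. So are the conjugate values. Hence each $L(s,f^\sigma\otimes\rho^\sigma)$ is holomorphic and nonzero at $1$.

Up to an equivariant quotient of Gauss sums, $L(1,f\otimes\rho)/\Omega(f,\rho)$ is multiplicative in $\rho$. It is equivariant for $1$ and $\eta$ by Shimura's theorem, and for the other terms by \eqref{eq:ratio}. This proves (i), and (ii) for $\chi=\chi_\epsilon$. One more application of \eqref{eq:ratio}, with $\chi'=\chi_\epsilon$, gives (ii) in general. \qed

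\section{Base change to an arbitrary number field}\label{sec:bc}

Dieulefait \cite[Thm.\,1.2]{Di} proved that every newform of weight $\ge2$ has a base change to every totally real field. It is compatible with local base change at all places, by local-global compatibility for Hilbert modular forms \cite{Ca}, \cite{Ta}. We deduce Thm.\,\ref{thm:bc} from this case.

The Whittaker series of all algebras of degree $m$ will be added into one sum. That sum is invariant under a Fourier transform which mixes the algebras and commutes with the Weyl element of $\GL_2$. The orbital integrals we use are twists of those of Jacquet--Rallis \cite{JR}. The use of their partial Fourier transforms, and the induction on $m$, are modelled on work of W.~Zhang \cite{Zh} and Beuzart-Plessis \cite{BP} on transfer and the fundamental lemma.

\subsection{Removing the supercuspidal places}

Call a totally real field $K$ \emph{good} if the theorem holds for all $F\supset K$. The extensions $L_\ell/\Q_\ell$ are solvable. By the Grunwald--Wang theorem, we can reach them at all places above the primes $\ell$ by successive totally real cyclic extensions of prime degree. We show that $K$ is good if all the extensions $K'/K$ which realize the next prescribed local step are good. We use cyclic base change and descent \cite{La}.

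Fix $F\supset K$. Choose two such extensions $K_1,K_2$ with $FK_1$, $FK_2$ distinct and different from $F$. Descend $\pi_{FK_i}$ to $\tau_i$ over $F$. The $\tau_i$ have the same cuspidal base change to $FK_1K_2$, so they differ by a character of $\Gal(FK_1K_2/F)$. After changing the descents, $\tau_1=\tau_2=\tau$.

Let $K'\not\subset FK_1K_2$ be a third extension. Then $\tau_{FK'}$ differs from $\pi_{FK'}$ by a character of $\Gal(FK'K_i/FK')$, for $i=1$ and for $i=2$. Now $\pi_{FK'}$ has no nontrivial self-twist, its base changes being cuspidal. The two characters are therefore equal, hence trivial. We can make $K'$ split at any given place not above the primes $\ell$, so $\tau$ has the required local components.

It remains to treat the following situation: \emph{$K$ is totally real, and $\pi_K$ is nowhere supercuspidal.} From now on $\pi_F$ denotes the tensor product of the local base changes. We prove by induction on $m=[F:K]$ that it is cuspidal automorphic. Fix $F$, and assume the result in degrees $<m$. Put $\kappa=k-1$, and let $\psi$ be the standard character of $\A_K/K$.

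\subsection{Kirillov models}

For a real place $v$ of $K$, put $B_v=\C$ and $\mu(z)=(z/|z|)^\kappa$. For a finite place, $\pi_{K,v}$ is the generic constituent of a representation induced from characters $(\mu_1,\mu_2)$; put $B_v=K_v\times K_v$ and $\mu=\mu_1\otimes\mu_2$. The character $\mu$ is unitary unless $\pi_{K,v}$ is special, in which case we call $v$ \emph{special}.

Let $\sw=\left(\begin{smallmatrix}0&-1\\1&0\end{smallmatrix}\right)$. The \emph{Fourier transform} on a quadratic space will mean the action of $\sw$ in the Weil representation. It has kernel $\psi(-(x,y))$, includes a Weil index, and is compatible with orthogonal sums.

For an \'etale $K_v$-algebra $R$, let $\cK(R)$ be the Kirillov model, for $\psi\circ\Tr$, of the base change of $\pi_{K,v}$ to $R$. At infinity we take smooth vectors. Given $c\in R^*$ and a Schwartz function $\Phi$ on $B_v\otimes R$, put
$$
k_\Phi(\alpha)=|\alpha|^{1/2}\int_{cz\bar z=\alpha}\Phi(z)\,\mu(N_{B_v\otimes R/B_v}z)\,dz\qquad(\alpha\in R^*),
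$$
using a Haar measure on the group $z\bar z=1$. We recall two facts from \cite[\S\S1--6]{JL}.
\begin{enumerate}
\item[(a)] If $v$ is not special, $\Phi\mapsto k_\Phi$ is a continuous $\SL_2(R)$-map from the Weil representation of $cz\bar z$ to $\cK(R)$. It is onto if $v$ is finite.
\item[(b)] If $v$ is special, it is an $\SL_2(R)$-map onto the Kirillov model of the reducible principal series. In that model, $\cK(R)$ is the subspace of functions in $L^2(R^*)$, and the action on $\cK(R)$ is unitary.
\end{enumerate}

For an \'etale $K$-algebra $E$, let $\cK(E)$ be the restricted tensor product, completed at infinity. Put $\Lambda(k)=\sum_{\alpha\in E^*}k(\alpha)$. By the usual bounds on Whittaker functions, $\Lambda$ is continuous and $g\mapsto\Lambda(gk)$ has moderate growth. The form $\Lambda$ is invariant under rational upper triangular matrices. If the base change to each factor of $E$ is cuspidal automorphic, then $\Lambda(k)$ is the value at $1$ of a cusp form, so that
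\begin{equation}\label{eq:vor}
\Lambda(\sw k)=\Lambda(k).
\end{equation}

\subsection{Orbital integrals}

Let $V$ be a hermitian space of rank $n$ over $B_v$, and $\fh$ the space of its self-adjoint endomorphisms. On Schwartz functions $\varphi(X,x)$ on $\fh\times V$ there are two commuting Fourier transforms: $\sF$ in $X$, for the form $\frac12\tr X^2$, and $\sH$ in $x$, for the form $\langle x,x\rangle$.

Attach to $(X,x)$ the polynomials $P,Q$ and the numbers $\Delta,\delta$ given by
\begin{gather*}
P=\det(t-X),\qquad Q/P=\langle(t-X)^{-1}x,x\rangle,\\
\Delta=\det\big(\langle X^{i+j}x,x\rangle\big)_{0\le i,j<n},\qquad \delta=\det(x,Xx,\dots,X^{n-1}x).
\end{gather*}
Up to sign, $\Delta$ is the resultant of $P$ and $Q$. If $\Delta\neq0$, the fibre over $(P,Q)$ is empty or is one free orbit of $\U(V)$. Define $O(\varphi;P,Q)$ to be zero in the first case, and in the second to be
$$
|\Delta|^{1/2}\int_{\U(V)}(\varphi\cdot\mu\circ\delta)(gXg^{-1},gx)\,dg.
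$$

\subsubsection{Fixing $P$}\label{sec:fixP}
Let $P$ be separable, $R=K_v[t]/P$, and $\theta$ the class of $t$. We replace $Q$ by the element $\alpha\in R$ with $Q/P=\Tr(\alpha/(t-\theta))$. Then $|\Delta|^{-1}dQ$ is a Haar measure on $R^*$.

An element $X$ with characteristic polynomial $P$ identifies $V$ with $B_v\otimes R$, with a form $\Tr(cz\bar z)$, and then $\alpha=cz\bar z$. Let $T$ be the centralizer of $X$. The conjugacy class of $X$ contributes to $O(\varphi;P,\cdot)$ a nonzero constant times
\begin{equation}\label{eq:fixP}
\int_{\U(V)/T}\mu(\det g)\,k_{\varphi(gXg^{-1},\,g\,\cdot\,)}\,dg.
\end{equation}
There is one such class if $v$ is finite, and there are finitely many if $v$ is real. Since $\sH$ commutes with $\U(V)$,
\begin{equation}\label{eq:weyl}
O(\sH\varphi;P,\cdot)=\sw\,O(\varphi;P,\cdot).
\end{equation}
As $X$ moves among the generators of $R$, the vector \eqref{eq:fixP} is locally constant for $v$ finite, and continuous for $v$ real.

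\subsubsection{Lowering the rank}
Suppose that the coefficient $a=\langle x,x\rangle$ of $t^{n-1}$ in $Q$ is nonzero. Fix $e\in V$ with $\langle e,e\rangle=a$, and give $V'=e^\perp$ the form $a^{-1}\langle\,,\rangle$. Write $Xe=de+y$ with $y\in V'$, and let $X'$ be the compression of $X$ to $V'$. Then
$$
\tfrac12\tr X^2=\tfrac12d^2+\tfrac12\tr X'^2+\langle y,y\rangle_{V'},
$$
so that $\sF=\sF_d\,\sF'\,\sH'$ in these coordinates. Primes denoting the invariants of $(X',y)$, one has
\begin{equation}\label{eq:euclid}
Q=aP',\qquad P=(t-d)P'-Q',\qquad\Delta=a^n\Delta'.
\end{equation}
In particular, $|\Delta|^{-1}dP\,dQ$ is a function of $a$ times $da\,dd\,|\Delta'|^{-1}dP'dQ'$.

Let $\varphi$ have compact support in $x$. Choose a smooth function $\zeta$ on $\U(V)$, with support proper over $\U(V)/\U(V')$ and with integral $1$ on each coset. Put
$$
\varphi^\flat(d,X',y)=\int\zeta(g)\,\mu(\det g)\,\varphi(gXg^{-1},ge)\,dg.
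$$
This is a Schwartz function. For a constant $c(a)\ne0$,
\begin{equation}\label{eq:lower}
O(\varphi;P,Q)=c(a)\,O(\varphi^\flat(d,\cdot);P',Q'),\qquad(\sF\varphi)^\flat=\sF_d\sF'\sH'\varphi^\flat.
\end{equation}
At finite places we take $V=B_v^n$ and $e=ze_1$. We identify $V'$ with $B_v^{n-1}$ by dividing by $z$.

\subsubsection{Special places}
For $v$ special, call $\varphi$ \emph{admissible} if $O(\varphi)$ is square integrable for $|\Delta|^{-1}dP\,dQ$.

\begin{lem}\label{lem:adm}
Let $\varphi$ be admissible. Then $O(\varphi;P,\cdot)\in\cK(R)$ for every separable $P$. The functions $\sH\varphi$, $\sF\varphi$ and $\varphi^\flat(d,\cdot)$ are admissible, and $\sH,\sF$ preserve the norm of $O(\varphi)$.
\end{lem}

\begin{proof}
By Fubini's theorem, $O(\varphi;P,\cdot)$ is in $L^2(R^*)$ for almost every $P$. By local constancy this holds for every separable $P$. Now (b) and \eqref{eq:weyl} give the first assertion and those on $\sH$.

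In the coordinates $(a,d,P',Q')$, the function $O(\varphi)$ is locally constant in $(a,d)$, uniformly in $(P',Q')$. For $d$ this follows from \eqref{eq:lower}. For $a$ it follows from $\varphi(X,zx)=\varphi(X,x)$ for $z$ near $1$. So every $\varphi^\flat(d,\cdot)$ is admissible. The assertions on $\sF$ follow from \eqref{eq:lower}, induction on $n$, and Plancherel's formula in $d$.
\end{proof}

\subsection{A summation formula}

Take hermitian spaces $V_v$ of rank $n$, with arbitrary signatures at infinity. Let $\varphi=\varphi_\infty\otimes\bigotimes_{v<\infty}\varphi_v$, where almost all $\varphi_v$ are the characteristic functions of the integral points. Define
$$
\Sigma(\varphi)=\sum_{(P,Q)\in K^{2n},\ \Delta\ne0}O(\varphi;P,Q).
$$

\begin{lem}\label{lem:conv}
The sum converges absolutely, and is continuous in $\varphi_\infty$.
\end{lem}

\begin{proof}
Only $(P,Q)$ in a lattice occur. Let $W=(x,Xx,\dots,X^{n-1}x)$; an element $g$ sends it to $gW$.

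At a finite place, $\U(V)=\GL_n(K_v)$. Boundedness of $gW$ places $g^{-1}\cO_v^n$ between two lattices whose relative index is $\ll|\Delta|_v^{-1}$. Counting these lattices gives $|O_v|\le C_v|\Delta|_v^{-A}$, where $A$ is fixed and $C_v=1$ for almost all $v$.

At a real place, diagonalize the Gram matrix of $W$ by an orthogonal matrix. This gives a base point of the orbit at which $\|W^{-1}\|$ is polynomially bounded in $\|(P,Q)\|$ and $|\Delta|_v^{-1}$. Hence $\|g\|$ and $\|(P,Q)\|$ are polynomially bounded in $\|(gXg^{-1},gx)\|$ and $|\Delta|_v^{-1}$. Some negative power of $\|g\|$ is integrable. So, for every $b$, $|O_v|$ is at most a Schwartz seminorm times $|\Delta|_v^{-A}(1+\|(P,Q)\|)^{-b}$.

On the lattice, the product formula bounds all these powers of $\Delta$ by a polynomial in $\|(P,Q)\|$.
\end{proof}

An auxiliary place will remove the degenerate terms. Let $J_n$ be the $n\times n$ matrix with entries $1$ next to the diagonal and $0$ elsewhere. Its eigenvalues are distinct. Choose a place $u\nmid2$ of $K$, split completely in $F$, at which $\pi_K$ and $\psi$ are unramified. We also require that the characteristic polynomials of $J_1,\dots,J_m$ split into distinct linear factors modulo $u$. With $\varpi$ a uniformizer, put
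$$
\varphi^\pm_n(X,x)=\psi\big(\tfrac12\tr X^2\pm\langle x,x\rangle\big)\cdot 1\big[(X,x)-\varpi^{-1}(J_n,e_1)\text{ is integral}\big].
$$
Completing the square shows that $\sH\varphi^+_n=\varphi_n^-$, and that $\sF\varphi_n^\pm$ has the same support as $\varphi_n^\pm$. On this support, $P$ is separable and $a\ne0$.

Call $\varphi$ a \emph{test function} if $\varphi_u=\varphi_n^\pm$ and $\varphi_v$ is admissible at the special places.

\begin{prop}\label{prop:sum}
For $n\le m$, every test function satisfies $\Sigma(\sF\varphi)=\Sigma(\varphi)$.
\end{prop}

\begin{proof}
We use induction on $n$, the case $n=0$ being empty. By Lem.\,\ref{lem:conv} we may suppose that $\varphi_\infty$ has compact support in $x$. Only terms with $a\in K^*$ occur on either side. Fix $a$; it must be represented by every $V_v$. By \eqref{eq:euclid} and \eqref{eq:lower}, we have to prove
\begin{equation}\label{eq:step}
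\sum_{d\in K}\Sigma\big(\varphi^\flat(d,\cdot)\big)=\sum_{d\in K}\Sigma\big((\sF_d\sF'\sH'\varphi^\flat)(d,\cdot)\big).
\end{equation}

At almost all places, $\GL_n(\cO_v)$ is transitive on the integral vectors of norm $a$. There $\varphi_v^\flat$ can be taken to be the characteristic function of the integral points. At $u$, the vectors of norm $a$ in the support, if there are any, form the orbit of a suitable $e=ze_1$ under the principal congruence subgroup. That subgroup fixes the factor of $\varphi_n^\pm$ depending on $X$. Hence $\varphi_u^\flat$ can be taken to be a multiple of $1_{\cO_u}(d)\,\varphi_{n-1}^+(X',y)$.

Thus $\varphi'=\varphi^\flat(d,\cdot)$ and $\sH'\varphi'$ are multiples of test functions, by Lem.\,\ref{lem:adm}. Each $P'$ which occurs is separable of degree $<m$. So \eqref{eq:vor} holds for $K[t]/P'$, and \eqref{eq:weyl} gives $\Sigma(\varphi')=\Sigma(\sH'\varphi')$. By induction this equals $\Sigma(\sF'\sH'\varphi')$. The last expression is a Schwartz--Bruhat function of $d\in\A_K$, and Poisson's formula gives \eqref{eq:step}.
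\end{proof}

\subsection{From totally real fields to $F$}

Take $n=m$. At each real place, take $V_v=\C\otimes_\R F_v$ with the trace form, where $F_v=F\otimes_KK_v$. Call $\varphi_v$ \emph{real} if $\sF\varphi_v$ is supported where $X$ has real eigenvalues.

Let $\varphi$ be a test function with $\varphi_u=\varphi_m^+$, which is real at all infinite places. Only totally real algebras occur in $\Sigma(\sF\varphi)$, and Dieulefait's theorem gives \eqref{eq:vor} for them. Therefore
$$
\Sigma(\varphi)=\Sigma(\sF\varphi)=\Sigma(\sH\sF\varphi)=\Sigma(\sF\sH\varphi)=\Sigma(\sH\varphi).
$$
Let $\theta$ be a generator of $F/K$, with polynomial $P_\theta$. At one finite place other than $u$, multiply $\varphi$ by the characteristic function of a neighbourhood of $P_\theta$ in the space of polynomials. Let that neighbourhood shrink. By dominated convergence,
\begin{equation}\label{eq:defect}
D\big(O(\varphi;P_\theta,\cdot)\big)=0,\qquad\text{where }D=\Lambda-\Lambda\circ\sw\text{ on }\cK(F).
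\end{equation}

We determine which vectors arise in \eqref{eq:defect}.

At $u$, let $\theta$ be close to a fixed element of $F_u=K_u^m$ with the characteristic polynomial of $\varpi^{-1}J_m$. Up to a scalar we get one vector $k_u$. It is nonzero, because on the orbit of $\varpi^{-1}(J_m,e_1)$ the integrand is constant on its support.

At any other finite place, every vector $k_\Phi\in\cK(F_v)$ arises. Take $\varphi_v$ to be $\Phi(x)$ times the characteristic function of the set of $g\theta'g^{-1}$, with $g$ in a small compact open subgroup and $\theta'\in F_v$ near $\theta$. Its orbital integrals are bounded multiples of $k_\Phi$ for $P$ near $P_\theta$, and vanish for other $P$. So it is admissible.

At a real place, let $\cU_v\subset\cK(F_v)$ be the closed span of the $O(\varphi_v;P_\theta,\cdot)$, for $\varphi_v$ real and $\theta$ a generator of $F_v$.

Let $S$ consist of $u$ and the infinite places. Weak approximation for $\theta$, and continuity, now give
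\begin{equation}\label{eq:defect2}
D(k_\infty\otimes k_u\otimes k')=0\qquad\text{for all }k_\infty\in\textstyle\bigotimes_v\cU_v\text{ and }k'\in\pi_F^S.
\end{equation}

\subsection{The infinite places}

\begin{prop}\label{prop:arch}
There is a nonzero vector $k_v$ such that $gk_v\in\cU_v$ for all $g$ in a neighbourhood of $1$ in $\SL_2(F_v)$.
\end{prop}

\begin{proof}
\emph{Separating the places $w\mid v$.} Write $V_v=\bigoplus V_w$, $L=\prod\U(V_w)$ and $\mathfrak m=\bigoplus\fh(V_w)$. Let $\mathfrak n$ be the off-diagonal part of the Lie algebra of $\U(V_v)$. Let $\theta_1\in F_v$ have coordinates $0$ at real $w$ and $i$ at complex $w$. Let $Z\in F_v$ have distinct real coordinates.

Take $\theta=rZ+\theta_1$ and $\varphi_v=\beta(X-rZ)\Phi(x)$, where $\sF\beta$ has compact support in the open set of matrices with distinct real eigenvalues. This $\varphi_v$ is real. We let $r\to\infty$ in \eqref{eq:fixP}.

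The map $(\xi,Y)\mapsto e^\xi(Z+Y)e^{-\xi}$ is a local diffeomorphism $\mathfrak n\times\mathfrak m\to\fh$ at $0$. So, for a small fixed $\varepsilon$, the $X$ with polynomial $P_\theta$ and $\|X-rZ\|<\varepsilon r$ are of the form
$$
X=e^{\xi/r}(rZ+l\theta_1l^{-1})e^{-\xi/r}\quad(l\in L/T),
$$
with $\|X-rZ\|\gg\|\xi\|+\|l\theta_1l^{-1}\|$. The other $X$, in any conjugacy class, contribute $O(r^{-b})$ for every $b$. Indeed $\beta$ decreases rapidly, while the spectral projectors of $X$ provide a conjugating element of polynomial size.

By dominated convergence, $r^{\dim\mathfrak n}$ times \eqref{eq:fixP} tends to a nonzero multiple of
$$
\int_{L/T}\beta_L(l\theta_1l^{-1})\,\mu(\det l)\,k_{\Phi\circ l}\,dl,\qquad\beta_L(Y)=\int_{\mathfrak m^\perp}\beta(Y+Y')\,dY'.
$$
Up to a constant, $\sF\beta_L$ is the restriction of $\sF\beta$ to $\mathfrak m$.

Let $\cU_w$ be the closed span of the analogous integrals for $V_w$ alone, where $\sF\beta_w$ has compact support among matrices with distinct real eigenvalues. Translating $\sF\beta_w$ by a scalar matrix only multiplies such an integral by a nonzero constant. We can thus separate the spectra of the different blocks, and we conclude that $\cU_v\supset\bigotimes\cU_w$.

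Each $\cU_w$ is stable under $\SL_2(\R)$, whose Weil action commutes with $\U(V_w)$. For real $w$ it contains every $k_\Phi$, and there is nothing more to prove.

\smallskip
\emph{A complex place.} Identify $V_w$ with $\C^2$, so that
$$
\langle x,x\rangle=2\,{\rm Im}(\bar z_1z_2),\qquad\theta_1={\rm diag}(i,-i),\qquad\alpha=iz_1\bar z_2.
$$
Then $\U(V_w)=\U(1)\SL_2(\R)$ and $T=\{{\rm diag}(t,\bar t^{-1})\}$. Write
$$
X=x_0+i\begin{pmatrix}x_1&x_2+h\\x_2-h&-x_1\end{pmatrix}.
$$
Its eigenvalues are real and distinct when $h^2>x_1^2+x_2^2$.

Take $\beta_w=b_0(x_0)\,b(h)\,b_1(\varepsilon x_1,\varepsilon x_2)$. Here the three Fourier transforms have compact support, $\widehat b$ vanishes near $0$, and $b_0(0)=b_1(0)=1$. For small $\varepsilon$ this choice is allowed. Take also the ${\rm SO}(2)$-invariant function
$$
\Phi=(\bar z_1^2+\bar z_2^2)^\kappa\, e^{-2\pi(|z_1|^2+|z_2|^2)}.
$$
Use the Iwasawa decomposition and let $\varepsilon\to0$. We find $k_{\Phi_b}\in\cU_w$, where
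$$
\Phi_b(z_1,z_2)=\int_\R b(-h)\,\Phi(z_1,z_2+hz_1)\,dh.
$$

We compute this vector in the induced model. Let $I(a,a')$ be the space of smooth functions on $\C^2\setminus0$ which are homogeneous of type $t^a\bar t^{a'}$. Put
$$
\widetilde\Phi(z_1,z)=\int\Phi(z_1,z_2)\,\psi(\Tr(iz\bar z_2))\,dz_2.
$$
The representation $\cK(\C)$ is isomorphic to $I(-\kappa-1,\kappa-1)$, and $k_\Phi$ corresponds to the Godement section $\int\widetilde\Phi(t\,\cdot)\,t^{1+\kappa}\bar t^{1-\kappa}d^*t$ \cite[\S6]{JL}.

For our function, $\widetilde\Phi$ is a multiple of $\Phi$, and $\widetilde\Phi_b=c({\rm Im}(\bar z_1z))\,\widetilde\Phi$, where $c$ is a rescaling of $\widehat b$. We may take for $c$ any element of $C_c^\infty(\R_{>0})$. Evaluate the section at $(1,\tau)$, and put $y={\rm Im}\,\tau$ and $\varrho=(1+|\tau|^2)/y$. The value is $0$ for $y\le0$. For $y>0$ it is a nonzero constant times
$$
(1+\bar\tau^2)^\kappa\, y^{-\kappa-1}\int c(s)\,s^\kappa e^{-2\pi s\varrho}\,ds.
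$$
Now $\varrho=(1+\bar\tau^2)/y+2i\bar\tau$, and
$(d/dy)^\kappa(y^{\kappa-1}e^{A/y})=(-A)^\kappa y^{-\kappa-1}e^{A/y}$. The section is therefore a nonzero multiple of
$$
\partial_\tau^\kappa(y^{\kappa-1}G_c),\qquad G_c=\int c(s)\,e^{-2\pi s\varrho}\,ds.
$$

By Bol's lemma, $\partial_\tau^\kappa$ is an $\SL_2(\C)$-map $I(\kappa-1,\kappa-1)\to I(-\kappa-1,\kappa-1)$. Multiplication by $y^{\kappa-1}$ is $\SL_2(\R)$-equivariant, starting from functions on the upper half plane $\mathbb H$.

The function $\varrho$ is twice the hyperbolic cosine of the distance to $i$. As a positive bump $c$ is translated to infinity, the normalized $G_c$ form an approximate identity on $\mathbb H$. They decay faster than any exponential of the distance, with all their derivatives. So, for $G\in C_c^\infty(\mathbb H)$, the convolutions $G*G_c$, extended by zero, tend to $G$ in $C^\infty(\PP^1(\C))$.

It follows that $\cU_w\supset\partial_\tau^\kappa\, C_c^\infty(\mathbb H)$. Any nonzero vector of this space stays in it under the elements of $\SL_2(\C)$ close to $1$.
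\end{proof}

\subsection{End of the proof of Thm.\,\ref{thm:bc}}

Put $G=\GL_2/F$ and $k_S=\bigotimes k_v\otimes k_u$. For $k'\in\pi_F^S$, put $\phi(g)=\Lambda(g(k_S\otimes k'))$.

The form $D$ is invariant under rational diagonal matrices, and these are dense in the diagonal torus of $G(F_S)$. By \eqref{eq:defect2} and Prop.\,\ref{prop:arch}, we get $\phi(\sw g)=\phi(g)$ whenever $g_S$ is a diagonal matrix times an element close to $1$. In other words, there are disjoint neighbourhoods $A$ of $\infty$ and $A'$ of $0$ in $\PP^1(F_S)$ such that
\begin{equation}\label{eq:partial}
\phi(\sw g)=\phi(g)\qquad\text{if }\infty\in g_SA\text{ and }0\in g_SA'.
\end{equation}

For $a\in\PP^1(F)$, put $\phi_a(g)=\phi(\gamma g)$, where $\gamma\in G(F)$ sends $a$ to $\infty$. This does not depend on $\gamma$. Suppose that $a\in g_SA$ and $a'\in g_SA'$. Choosing $\gamma$ which also sends $a'$ to $0$, we see from \eqref{eq:partial} that $\phi_a(g)=\phi_{a'}(g)$. Both open sets contain rational points. Hence
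$$
\Theta(g):=\phi_a(g),\qquad a\in\PP^1(F)\cap g_SA,
$$
is independent of $a$.

The function $\Theta$ is left invariant under $G(F)$. Locally it is one of the $\phi_a$. So it is smooth, and has the central and infinitesimal characters of $\pi_F$. It depends $G(\A^S)$-equivariantly on $k'$. Where $\infty\in g_SA$ it equals $\phi$, whose Whittaker coefficient on the diagonal is $k_S\otimes k'$. Thus $\Theta\neq0$ if $k'\ne0$.

To check moderate growth, let $g_{\rm fin}$ vary in a compact set. At infinity, $g_SA$ contains a ball whose radius is at least a negative power of $\|g\|$. So $a$ can be chosen of height polynomial in $\|g\|$, and the moderate growth of $\phi$ gives that of $\Theta$.

Project $\Theta$ on a type of the maximal compact subgroup at infinity, and take an irreducible subquotient of the representation it generates. We obtain an automorphic representation $\tau$ with $\tau^S\simeq\pi_F^S$, and with the central and infinitesimal characters of $\pi_F$.

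If $\tau$ were not cuspidal, it would be a constituent of a representation induced from two Hecke characters. The infinitesimal character forces these to be algebraic, after a twist by $|\cdot|^{\kappa/2}$. The Galois representation of $f$ would then be reducible over $F$. This is impossible for a non-CM form \cite{Ri}.

So $\tau$ is cuspidal, hence generic. At each infinite place, there is only one generic representation with the given central and infinitesimal characters. Thus $\tau$ agrees with $\pi_F$ away from $u$. A second choice of $u$ and strong multiplicity one give $\tau\simeq\pi_F$. This completes the induction. \qed

\section{Examples}\label{sec:ex}

\subsection{Modular abelian varieties over a number field}

For $f\in\mathcal S(M,p)$, let $A_f$ be the corresponding simple factor of some $J_1(Mp^n)$. Let $\Omega^\pm$ be the determinant of the periods of a rational basis of its differentials on a basis of $H_1(A_f(\C),\Q)^\pm$. Modulo $\Q^*$, it is the product of the $u^\pm(f^\sigma)$ over the conjugates of $f$. Taking this product in Thm.\,\ref{thm:main}, with $\rho=\Ind_F1$, gives the following.

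\begin{cor}
Let $F$ be any number field, of signature $(r_1,r_2)$ and discriminant $D_F$. For all but finitely many $f\in\mathcal S(M,p)$,
$$
L(A_f/F,1)\ \in\ \Q^*\cdot\frac{|\Omega^+|^{r_1+r_2}\,|\Omega^-|^{r_2}}{|D_F|^{(\dim A_f)/2}}.
$$
\end{cor}

This is the rank zero Birch--Swinnerton-Dyer formula modulo $\Q^*$. We make no claim on the group $A_f(F)$. For an explicit case, take $M=1$ and $p=11$. The Hida family of Ramanujan's cusp form contains infinitely many weight two forms of $11$-power level, and the corollary applies to almost all of them.

\subsection{Representations which are not monomial}

Let $\rho$ be a two-dimensional icosahedral representation on which complex conjugation acts trivially. For almost all $f\in\mathcal S(M,p)$, the quotient
$$
\frac{L(1,f\otimes\rho)}{g(\det\rho)\,u^+(f)^2}
$$
is a nonzero element of the field $\Q(f,\rho)$ generated by the coefficients of $f$ and the traces of $\rho$. The automorphic form expected to correspond to $\rho$ is a Maass form, which is not cohomological. Its existence is not used.

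\subsection{The ratio $c^+/c^-$}

Apply \cite[Prop.\,3.1.1]{DR}, a result due to Yoshida, to $M(f)$ and the Artin motive of $\rho$. It says that $c^+/c^-$ for the tensor product is the $(d^+-d^-)$-th power of $c^+/c^-$ for $M(f)$. In weight two there are no two successive critical points, and the two periods are exchanged instead by an odd quadratic character $\eta$. Thm.\,\ref{thm:main} gives the corresponding statement on $L$-values. For every $\rho$ and almost all $f\in\mathcal S(M,p)$,
$$
g(\eta)^{\dim\rho}\,\frac{L(1,f\otimes\rho)}{L(1,f\otimes\rho\eta)}\ \in\ \Q(f,\rho)^*\cdot\left(\frac{u^+(f)}{u^-(f)}\right)^{d^+-d^-}.
$$
In particular, the ratio is algebraic when complex conjugation has trace zero on $\rho$.

\end{document}
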